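\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\FA}{\mathrm{FA}}
\newcommand{\FC}{\mathrm{FC}}
\newcommand{\Sm}{\mathrm{S}}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Hess}{Hess}

\title[Fixed points of torsion-free lattices]{Global fixed points for torsion-free lattices\\ acting on contractible complexes}
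\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n$ we exhibit a closed locally symmetric manifold of nonpositive curvature whose fundamental group has a global fixed point whenever it acts on a contractible $n$--dimensional complex. No curvature or finiteness condition is imposed on the complex. The groups are principal congruence subgroups of cocompact lattices in $\Spin(r,r)$. We show that if the level is a power of a prime $p$ and $r$ is large, then in dimensions up to $n$ these groups satisfy Smith's theorem, as if they were finite $p$--groups. If the level is not a prime power, then the fixed point property fails in dimension four.
\end{abstract}

\maketitle

\section{Introduction}

By an {\em action} of a group on a CW complex we mean a cellular action in which any element that preserves a cell fixes it pointwise. A simplicial action has this form after barycentric subdivision. A group has {\em property $\FC_n$} if each of its actions on a contractible CW complex of dimension at most $n$ has a global fixed point. The complex need not be locally finite, and the action need not be proper or cocompact.

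Property $\FC_1$ is Serre's property $\FA$ \cite{Serre}. Property $\FC_n$ implies Farb's property $\FA_n$ \cite{Farb}, which concerns only $\mathrm{CAT}(0)$ complexes. The two are far apart. Every finite group has $\FA_n$ for all $n$, whereas $\ZZ/6$ does not have $\FC_4$ (Conner and Floyd \cite{CF}). Leary \cite{Leary} proposed the least $n$ for which $\FC_n$ fails as an invariant of a group.

Here is what is known about infinite groups when $n$ is large.
\begin{enumerate}
\item (Arzhantseva, Bridson, Januszkiewicz, Leary, Minasyan and \'Swi\k{a}tkowski \cite{ABJLMS}) There are non-elementary hyperbolic groups with $\FC_n$. They are generated by finite $p$--groups, and the fixed points come from this torsion.
\item (Petrosyan \cite{Petrosyan}) There are finitely generated torsion-free simple groups with $\FC_n$.
\item (Fr\k{a}czyk and Lowe \cite{FL}) A cocompact lattice in $\SL_m(\RR)$ has a {\em finite orbit} on every contractible simplicial complex of dimension less than $\lfloor m/8\rfloor$.
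\item (Bader, Bader, Bader and Sauer \cite{BBBS}) A lattice in a simple $p$--adic group has a finite orbit on every contractible simplicial complex of dimension less than the rank.
\end{enumerate}
In a complete $\mathrm{CAT}(0)$ space a finite orbit gives a fixed point. In a contractible complex it does not, and every lattice in (3) and (4) has a finite index subgroup without $\FC_4$ (see Section \ref{sec:other}). These results therefore leave the following question open.

\begin{question}\label{q:main}
Is there, for every $n$, a torsion-free lattice with $\FC_n$? Is there a closed aspherical manifold of positive dimension whose fundamental group has $\FC_n$?
\end{question}

We have not found this question stated in print. To our knowledge it was not known whether a nontrivial group with a finite classifying space can have $\FC_n$ for large $n$. We answer both parts affirmatively.

Let $r$ be a positive multiple of $4$. The quadratic form
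\begin{equation}\label{eq:form}
f=x_1^2+\dots+x_r^2-\sqrt2\,(y_1^2+\dots+y_r^2)
\end{equation}
gives a cocompact arithmetic lattice $\Gamma_r$ in $\Spin(r,r)$. We specify the integral structure in Section \ref{sec:lattices}. Let $\Gamma_r(\ell)$ be its principal congruence subgroup of level $\ell$, which is torsion-free for $\ell\geq3$. Given $n\geq1$ and a prime $p$, let $q$ be the least power of $p$ with $q\geq\max\{n+1,5\}$, and put
\[ r(n,p)=(2q)^{n+2}. \]

\begin{theorem}\label{thm:main}
Let $\ell>1$ be a power of the prime $p$, and let $r\geq r(n,p)$ be a multiple of $4$. If $\Gamma_r(\ell)$ acts on a mod $p$ acyclic CW complex of dimension at most $n$, then its fixed set is nonempty and mod $p$ acyclic. In particular, $\Gamma_r(\ell)$ has $\FC_n$.
\end{theorem}

\begin{cor}\label{cor:manifold}
For every $n$ there is a closed locally symmetric manifold of noncompact type whose fundamental group has $\FC_n$.
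\end{cor}

The condition on the level is necessary.

\begin{cor}\label{cor:level}
Fix $n\geq4$ and $\ell\geq2$. For all sufficiently large multiples $r$ of $4$, the group $\Gamma_r(\ell)$ has $\FC_n$ if and only if $\ell$ is a prime power.
\end{cor}

The proof of Theorem \ref{thm:main} has two independent parts. The first shows that the finite orbits do more than exist: together they form an acyclic subcomplex.

\begin{theorem}\label{thm:finite}
Let $\Gamma$ be a cocompact lattice in $\Spin(r,r)$, where $r$ is even and $r>12n$. If $\Gamma$ acts on a mod $p$ acyclic CW complex of dimension at most $n$, then the union of the finite orbits is mod $p$ acyclic.
\end{theorem}

The profinite completion of $\Gamma$ acts on this subcomplex. Although $\Gamma_r(\ell)$ is torsion-free for $\ell\geq 3$, its profinite completion contains a split Chevalley group, which has plenty of torsion. The second part is a fixed point theorem for that group. Write $E_r(\cO)$ for the elementary subgroup of the simply connected Chevalley group of type $D_r$ over a ring $\cO$.

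\begin{theorem}\label{thm:chevalley}
Let $\cO$ be a commutative ring whose additive group is finitely generated, and let $r\geq r(n,p)$. If $E_r(\cO)$ acts on a mod $p$ acyclic CW complex of dimension at most $n$, then its fixed set is mod $p$ acyclic.
\end{theorem}

We prove Theorem \ref{thm:chevalley} by applying Helly's theorem to fixed sets, a method used by Farb \cite{Farb} and Barnhill \cite{Barnhill} for $\mathrm{CAT}(0)$ spaces and combined with Smith theory in \cite{ABJLMS,Leary}. The method needs many subgroups with acyclic fixed sets. We supply them in Proposition \ref{prop:wreath}, which is an analogue for acyclic complexes of Bridson's principle that a group with many commuting conjugates has a fixed point in a low-dimensional $\mathrm{CAT}(0)$ space \cite{Bridson}. A result on finite orbits for products of Kazhdan groups appears in \cite{BBBS}.

Theorem \ref{thm:finite} rests on a gap in the dimensions of the subgroups of $\Gamma$. The idea of deducing such a gap from a spectral gap is due to Connell, McReynolds and Wang \cite{CMW1,CMW2}, and Fr\k{a}czyk and Lowe used it to obtain (3). The higher rank bound in \cite{CMW2} has a hypothesis on the growth of the subgroup, so we give a direct proof of the version we need.

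Sections 2 and 3 contain background on Smith theory and on spin groups. Theorems \ref{thm:chevalley} and \ref{thm:finite} are proved in Sections 4 and 5, and are combined in Section 6.

\section{Smith theory and Helly's theorem}

General references for this section are Bredon \cite{Bredon} and Brown \cite{Brown}.

\subsection{Definitions}
Fix a prime $p$ and an integer $n\geq1$. All chains, homology and cohomology have coefficients in $\FF=\ZZ/p$ unless a module is specified. We write $\widetilde C_*(X)$ for the augmented cellular chain complex of $X$, and we call $X$ {\em acyclic} if $\widetilde C_*(X)$ is exact. Since $\widetilde H_{-1}(\emptyset)=\FF$, an acyclic complex is nonempty.

Suppose $G$ acts on $X$. The fixed set $X^H$ of a subgroup $H$ is a subcomplex. If a cell $\tau$ meets the closure of a cell $\sigma$, then the stabilizer of $\tau$ contains the stabilizer of $\sigma$.

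\begin{defn}
A group $G$ has {\em property $\Sm_n$} (at the prime $p$) if $X^G$ is acyclic for every action of $G$ on an acyclic CW complex $X$ of dimension at most $n$.
\end{defn}

Thus $\Sm_n$ implies $\FC_n$.

\subsection{Finite $p$--groups and pro-$p$ groups}
We need Smith's theorem in a relative form, so we recall its proof.

\begin{lemma}\label{lem:smith}
Let a finite $p$--group $P$ act on a finite-dimensional CW complex $Z$, and let $k\geq0$. If $\widetilde H_j(Z)=0$ for all $j\geq k$, then $H_j(Z,Z^P)=0$ for all $j\geq k$. In particular, $P$ has $\Sm_n$.
\end{lemma}

\begin{proof}
The conclusion implies that $\widetilde H_j(Z^P)=0$ for $j\geq k$. By induction along a central series, we may therefore assume that $P=\langle t\rangle$ has order $p$. Put $C=\widetilde C_*(Z)$, $\lambda=1-t$ and $\nu=\lambda^{p-1}$. There are exact sequences of chain complexes
\[
0\to\nu C\oplus\widetilde C_*(Z^P)\to C\to\lambda C\to0,\qquad
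0\to\lambda C\oplus\widetilde C_*(Z^P)\to C\to\nu C\to0 .
\]
For $j\geq k$ they show that $H_j(\nu C)$ is a quotient of $H_{j+1}(\lambda C)$ and that $H_j(\lambda C)$ is a quotient of $H_{j+1}(\nu C)$. As $Z$ is finite-dimensional, $H_j(\nu C)=0$ for $j\geq k$. The complex $C_*(Z,Z^P)$ consists of free $\FF P$--modules, so the powers of $\lambda$ filter it with $p$ quotients, each isomorphic to $\nu C$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:prop}
Let a pro-$p$ group $P$ act with open cell stabilizers on a finite-dimensional acyclic CW complex $Y$. Then $Y^P$ is acyclic.
\end{lemma}

\begin{proof}
The complex $Y$ is the directed union of the subcomplexes $Y^N$, where $N$ ranges over the open normal subgroups of $P$. We show by downward induction on $k$ that $\widetilde H_j(Y^N)=0$ for all $j\geq k$ and all $N$. This is clear for $k>\dim Y$.

Suppose it holds for some $k\geq0$, and let $N'\subset N$. Applying Lemma \ref{lem:smith} to the action of $N/N'$ on $Y^{N'}$, we get $H_k(Y^{N'},Y^N)=0$. So $\widetilde H_{k-1}(Y^N)$ injects into $\widetilde H_{k-1}(Y^{N'})$. Passing to the limit over $N'$, it injects into $\widetilde H_{k-1}(Y)=0$. This completes the induction, and we take $N=P$.
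\end{proof}

\subsection{Helly's theorem}
The next lemma is the homological form of Helly's theorem, applied to fixed sets as in \cite{ABJLMS,Barnhill,Farb}.

\begin{lemma}\label{lem:helly}
Let $G$ be generated by subgroups $G_0,\dots,G_{n+1}$. Suppose that $\langle G_i:i\in I\rangle$ has $\Sm_n$ for every nonempty proper subset $I$ of $\{0,\dots,n+1\}$. Then $G$ has $\Sm_n$.
\end{lemma}

\begin{proof}
Let $G$ act on an acyclic complex $X$ of dimension at most $n$. Put $X_I=\bigcap_{i\in I}X^{G_i}$ and $U=\bigcup_iX^{G_i}$. In the Mayer--Vietoris resolution
\[
0\to\widetilde C_*(X^G)\to\bigoplus_{|I|=n+1}\widetilde C_*(X_I)\to\dots\to\bigoplus_{|I|=1}\widetilde C_*(X_I)\to\widetilde C_*(U)\to0,
\]
the $n+1$ middle terms have no homology. Hence
\[ \widetilde H_j(X^G)\cong\widetilde H_{j+n+1}(U)\cong H_{j+n+2}(X,U). \]
The last group vanishes for $j\geq-1$, because $\dim X\leq n$.
\end{proof}

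\section{Spin groups}

We collect the facts we need about Chevalley groups \cite{Steinberg}, arithmetic groups \cite{PlR} and harmonic analysis \cite{Knapp}.

\subsection{The split groups}
Let $\Spin_{2r}$ be the simply connected Chevalley group scheme of type $D_r$. Its roots are $\pm e_i\pm e_j$, for distinct $i,j\in\{1,\dots,r\}$. Let $\cO$ be a commutative ring with finitely generated additive group. The group $E_r(\cO)\subset\Spin_{2r}(\cO)$ is generated by the root elements $x_\alpha(t)$ with $t\in\cO$. For roots $\alpha\neq-\beta$, the commutator $[x_\alpha(t),x_\beta(t')]$ is $x_{\alpha+\beta}(\pm tt')$ if $\alpha+\beta$ is a root, and is trivial otherwise.

For $b\subset\{1,\dots,r\}$, let $E_b$ be the subgroup generated by the $x_\alpha(t)$ with $\alpha=\pm e_i\pm e_j$ and $i,j\in b$. It is finitely generated. The roots $e_i-e_j$ give a homomorphism $\SL_r(\ZZ)\to E_r(\cO)$. Using permutation matrices, we regard the alternating group $\Alt(b)$ as a subgroup of $E_b$. (We may assume that $\cO\neq0$.) An even permutation $\pi$ conjugates $x_\alpha(t)$ to $x_{\pi\alpha}(\pm t)$, and hence conjugates $E_b$ to $E_{\pi(b)}$.

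\begin{lemma}\label{lem:blocks}
Let $b,b'\subset\{1,\dots,r\}$.
\begin{enumerate}
\item[(i)] If $b\cap b'=\emptyset$, then $E_b$ and $E_{b'}$ commute.
\item[(ii)] If $b\cap b'\neq\emptyset$, then $E_b$ and $E_{b'}$ generate $E_{b\cup b'}$.
\item[(iii)] If $|b|\geq\max\{p,5\}$, then $E_b$ is generated by finitely many elements of order $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statements (i) and (ii) follow from the commutator relations and the identity
\begin{equation}\label{eq:roots}
\pm e_i\pm e_k=(\pm e_i-e_j)+(e_j\pm e_k).
\end{equation}
In (iii), the group $\Alt(b)$ is simple and contains an element of order $p$. So the normal subgroup $N$ of $E_b$ generated by the elements of order $p$ contains $\Alt(b)$. Let $\gamma$ be a root supported on $b$, and write $\gamma=\alpha+\beta$ as in \eqref{eq:roots} with $j\in b$. Choose $\pi\in\Alt(b)$ so that $\pi\alpha$ and $\beta$ have disjoint supports. Modulo $N$, the element $x_\alpha(t)$ equals $x_{\pi\alpha}(\pm t)$, and so commutes with $x_\beta(1)$. Thus $x_\gamma(\pm t)\in N$, and $N=E_b$. Finitely many elements of order $p$ suffice, since $E_b$ is finitely generated.
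\end{proof}

\subsection{The lattices $\Gamma_r(\ell)$}\label{sec:lattices}
In this subsection $k=\QQ(\sqrt2)$, $\cO=\ZZ[\sqrt2]$, and $r$ is a multiple of $4$. The form $f$ of \eqref{eq:form} has signature $(r,r)$ at one real place of $k$ and is definite at the other. It is a sum of $r/4$ copies of the Pfister form $\langle1,1\rangle\otimes\langle1,1\rangle\otimes\langle1,-\sqrt2\rangle$. Over a nonarchimedean local field this $8$--dimensional form is isotropic, and hence hyperbolic. So $f$ is hyperbolic at every finite place $v$ of $k$.

For $v\nmid2$ the lattice $\cO_v^{2r}$ is unimodular, and it is therefore an orthogonal sum of hyperbolic planes. Changing $\cO^{2r}$ at the place above $2$, we obtain an $\cO$--lattice $\Lambda\subset k^{2r}$ such that $(\Lambda_v,f)$ is isomorphic to $(\cO_v^{2r},\sum x_iy_i)$ for every finite $v$ (see \cite{OMeara}). Let $\cG$ be the spin group scheme of $(\Lambda,f)$. Then $\cG\cong\Spin_{2r}$ over each $\cO_v$. We define
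\[ \Gamma_r=\cG(\cO),\qquad\Gamma_r(\ell)=\ker\bigl(\cG(\cO)\to\cG(\cO/\ell\cO)\bigr). \]
These groups are cocompact lattices in the connected Lie group $\Spin(r,r)$. For $\ell\geq3$, the group $\Gamma_r(\ell)$ is torsion-free, by Minkowski's lemma applied to its action on the even Clifford algebra of $\Lambda$.

The congruence kernel of $\cG$ is central by Kneser \cite{Kneser}. It is then trivial by the computation of the metaplectic kernel \cite{PR}, since $\Spin(r,r)$ is not topologically simply connected (see also \cite[Section 9.5]{PlR}). Together with strong approximation, this gives the following.

\begin{theorem}\label{thm:csp}
The natural map from the profinite completion of $\Gamma_r$ to $\prod_v\cG(\cO_v)\cong\prod_v\Spin_{2r}(\cO_v)$ is an isomorphism. Here $v$ ranges over the finite places of $k$.
\end{theorem}

\subsection{The symmetric space}\label{sec:symm}
Let $r\geq4$ be even, let $G=\Spin(r,r)$, and let $\cX=G/K$ be the symmetric space, with base point $o$. It has dimension $r^2$. Scale its metric $\mathbf g$ so that a Cartan subspace $\fa$ is Euclidean $\RR^r$ with roots $\pm e_i\pm e_j$. The closed Weyl chamber $\fa^+$ is given by $a_1\geq\dots\geq a_{r-1}\geq|a_r|$. The half sum of the positive roots is $\rho=(r-1,\dots,1,0)$, so
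\begin{equation}\label{eq:rho}
|\rho|^2=\tfrac16\,r(r-1)(2r-1),\qquad\max_\alpha\,\langle\alpha,\rho\rangle=2r-3 .
\end{equation}

In Iwasawa coordinates, define $\beta(y\exp(a)\,o)=-\rho(a)$, for $y$ in the unipotent factor and $a\in\fa$. This is a multiple of a Busemann function, and $|\nabla\beta|=|\rho|$. The eigenvalues of its Hessian are $0$, with multiplicity $r$, and the numbers $\langle\alpha,\rho\rangle$ for $\alpha>0$. Their sum is $\Delta\beta=2|\rho|^2$, where $\Delta$ is the trace of the Hessian. Harish-Chandra's function is
\[ \Xi(x)=\int_Ke^{-\beta(kx)}\,dk . \]
Since $\Hess e^{-\beta}=e^{-\beta}(d\beta\otimes d\beta-\Hess\beta)$, averaging over $K$ gives
\begin{equation}\label{eq:xi}
\Delta\Xi=-|\rho|^2\,\Xi,\qquad|\nabla\Xi|\leq|\rho|\,\Xi,\qquad\Hess\Xi\geq-(2r-3)\,\Xi\,\mathbf g .
\end{equation}
A transitive group of isometries changes $\beta$ only by constants. So every covariant derivative of $\Xi$ is bounded by a constant times $\Xi$.

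We also regard $\Xi$ as a function on $G$. It satisfies $\Xi(g)=\Xi(g^{-1})$, and on $\fa^+$ the function $\Xi(\exp a)$ is at most a polynomial in $|a|$ times $e^{-\rho(a)}$. In the coordinates $G=K\exp(\fa^+)K$, the density of Haar measure is at most a constant times $e^{2\rho(a)}$.

The last ingredient is Oh's bound on matrix coefficients \cite[Theorem 1.1]{Oh}. We state it for the strongly orthogonal system $\{e_{2i-1}\pm e_{2i}\}$, whose half sum is
\[ \eta(a)=a_1+a_3+\dots+a_{r-1}. \]

\begin{theorem}[Oh]\label{thm:oh}
There is a constant $C$ with the following property. Let $\pi$ be a unitary representation of $G$ without nonzero invariant vectors, and let $v,w$ be $K$--invariant vectors. Then for all $a\in\fa^+$,
\[ |\langle\pi(\exp a)v,w\rangle|\leq C(1+|a|)^r\,e^{-\eta(a)}\,\|v\|\,\|w\| . \]
\end{theorem}

\section{Property $\Sm_n$ for Chevalley groups}

\subsection{Commuting conjugates}
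The following proposition gives many groups with $\Sm_n$ that are not $p$--groups. It applies, for example, to the wreath product $H\wr(\ZZ/p)^s$ when $p^s>n$ and $H$ is generated by finitely many elements of order $p$.

\begin{prop}\label{prop:wreath}
Let $A$ be a finite elementary abelian $p$--subgroup of a group $G$. Let $\Omega$ be a nonempty finite $A$--set whose orbits all have more than $n$ elements. For each $\omega\in\Omega$, let $\Sigma_\omega\subset G$ be a nonempty finite set of elements of order $p$. Suppose that
\begin{enumerate}
\item[(i)] $\Sigma_\omega$ and $\Sigma_{\omega'}$ commute elementwise whenever $\omega\neq\omega'$;
\item[(ii)] $a\Sigma_\omega a^{-1}=\Sigma_{a\omega}$ for all $a\in A$ and $\omega\in\Omega$;
\item[(iii)] $G$ is generated by $A$ and the sets $\Sigma_\omega$.
\end{enumerate}
Then $G$ has $\Sm_n$.
\end{prop}

\begin{proof}
Let $G$ act on an acyclic complex $X$ of dimension at most $n$. For a cell $\sigma$, put
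\[ D(\sigma)=\{\omega\in\Omega:\text{some element of $\Sigma_\omega$ does not fix }\sigma\}. \]
The cells with $|D(\sigma)|\leq n$ form an $A$--invariant subcomplex $X'$ containing $X^G$. If $A$ fixes a cell $\sigma$ of $X'$, then $D(\sigma)$ is an $A$--invariant set with at most $n$ elements, so it is empty. Thus
\begin{equation}\label{eq:fixed}
(X')^A=X^G .
\end{equation}
We will show that restriction in equivariant cohomology,
\begin{equation}\label{eq:res}
H^*_A(X,X^G)\to H^*_A(X',X^G),
\end{equation}
is injective, and then localize.

\smallskip
\textbf{Step 1}\quad {\em An auxiliary complex.} For $\omega\in\Omega$, let $Q_\omega$ be the chain complex
\[ \FF^{\Sigma_\omega}\longrightarrow\FF^{\Sigma_\omega}/\{\text{constant functions}\}, \]
placed in degrees $0$ and $-1$. Put $Q=\bigotimes_\omega Q_\omega$. By (ii), the group $A$ acts on $Q$, permuting the factors with the usual signs. The tensor product of the constant functions $1$ defines an $A$--equivariant quasi-isomorphism $\FF\to Q$.

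For a cell $\sigma$, define a subcomplex $Q_\omega(\sigma)\subset Q_\omega$ as follows. In degree $-1$ it is the whole of $Q_\omega$. In degree $0$ it consists of the functions supported on the elements of $\Sigma_\omega$ that fix $\sigma$. If $\omega\notin D(\sigma)$, then $Q_\omega(\sigma)=Q_\omega$. If $\omega\in D(\sigma)$, then the differential of $Q_\omega(\sigma)$ is injective. By the K\"unneth formula, the complex $Q(\sigma)=\bigotimes_\omega Q_\omega(\sigma)$ has no homology outside degree $-|D(\sigma)|$.

If $\tau$ meets the closure of $\sigma$, then $Q(\sigma)\subset Q(\tau)$. So for $Y=X$ and for $Y=X'$, the sum
\[ \mathcal K(Y)=\bigoplus_{\sigma\subset Y,\ \sigma\not\subset X^G}\sigma\otimes Q(\sigma) \]
is an $A$--invariant subcomplex of $C_*(Y,X^G)\otimes Q$.

\smallskip
\textbf{Step 2}\quad {\em The inclusion $\mathcal K(X)\to C_*(X,X^G)\otimes Q$ is a quasi-isomorphism.} Filter both sides by the degree in $Q$. The associated graded map is a direct sum, indexed by subsets $J\subset\Omega$ and choices of $s_\omega\in\Sigma_\omega$ for $\omega\notin J$. Its summands are the inclusions
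\[ C_*(X^P,X^G)\otimes W_J\to C_*(X,X^G)\otimes W_J , \]
where $P=\langle s_\omega:\omega\notin J\rangle$ and $W_J=\bigotimes_{\omega\in J}(Q_\omega)_{-1}$. By (i), $P$ is a finite $p$--group. So $X^P$ is acyclic by Lemma \ref{lem:smith}, and each summand is a quasi-isomorphism.

\smallskip
\textbf{Step 3}\quad {\em The map \eqref{eq:res} is injective.} Filter $\mathcal K(X)/\mathcal K(X')$ by the dimension of the cells. A cell $\sigma$ outside $X'$ contributes homology only in degree
\[ \dim\sigma-|D(\sigma)|\leq n-(n+1)=-1 . \]
Hence $H_j(\mathcal K(X'))\to H_j(\mathcal K(X))$ is an isomorphism for $j\geq0$. By Step 2, $\mathcal K(X)$ has no homology in negative degrees.

Let $\mathcal K'\subset\mathcal K(X')$ be the subcomplex spanned by the chains of positive degree and the cycles of degree $0$. We have shown that the composite
\[ \mathcal K'\to C_*(X',X^G)\otimes Q\to C_*(X,X^G)\otimes Q \]
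of $A$--equivariant chain maps is a quasi-isomorphism. Apply the hypercohomology functor $\mathrm{Ext}^*_{\FF A}(-,\FF)$, and use the quasi-isomorphism $\FF\to Q$. The second arrow becomes the map \eqref{eq:res}, and the composite becomes an isomorphism. So \eqref{eq:res} is injective.

\smallskip
\textbf{Step 4}\quad {\em Localization.} Let $e\in H^*(A)$ be the product of the Bocksteins of the nonzero elements of $H^1(A)$. It is not a zero divisor, and it restricts to zero on every proper subgroup of $A$. By \eqref{eq:fixed}, every cell of $X'$ outside $X^G$ has proper stabilizer in $A$. Filtering by skeleta, we see that $e^{n+1}$ annihilates $H^*_A(X',X^G)$. By Step 3, it annihilates $H^*_A(X,X^G)$.

Since $X$ is acyclic, $C_*(X,X^G)$ is equivariantly quasi-isomorphic to a shift of $\widetilde C_*(X^G)$, on which $A$ acts trivially. So, up to a shift,
\[ H^*_A(X,X^G)\cong H^*(A)\otimes\widetilde H^*(X^G) \]
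as $H^*(A)$--modules. Multiplication by $e$ is injective on this module. Therefore $\widetilde H^*(X^G)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:chevalley}}
We apply Helly's theorem twice. Recall that $q$ is a power of $p$ with $q\geq\max\{n+1,5\}$. Put $N=q^{n+2}$.

\begin{lemma}\label{lem:multiple}
If $|b|$ is a positive multiple of $N$, then $E_b$ has $\Sm_n$.
\end{lemma}

\begin{proof}
Let $A=A_0\times\dots\times A_{n+1}$, where each $A_i$ is elementary abelian of order $q$. Identify $b$ with $A\times M$ for a finite set $M$, and let $A$ act on $b$ by translation. This embeds $A$ in $\Alt(b)\subset E_b$. (When $p=2$, each nontrivial translation is a product of $|b|/2$ transpositions, and $|b|/2$ is even.)

For a nonempty set $I\subset\{0,\dots,n+1\}$, put $A_I=\prod_{i\in I}A_i$. Call the sets $(a+A_I)\times M$ the {\em $I$--blocks}. They partition $b$. Let $G_I$ be the group generated by $A$ and the groups $E_c$, where $c$ ranges over the $I$--blocks.

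Any two points of an $I$--block are joined by a chain of overlapping $\{i\}$--blocks with $i\in I$. By Lemma \ref{lem:blocks}(ii), it follows that $G_I$ is generated by the groups $G_{\{i\}}$ with $i\in I$. If $I=\{0,\dots,n+1\}$, then $b$ is the only $I$--block and $G_I=E_b$.

Now let $I$ be nonempty and proper, and let $\Omega$ be the set of $I$--blocks. The group $A$ acts transitively on $\Omega$, and $|\Omega|\geq q>n$. Each block has at least $q\geq\max\{p,5\}$ elements. Fix a block $c$. By Lemma \ref{lem:blocks}(iii), the group $E_c$ has a finite generating set $\Sigma_c$ consisting of elements of order $p$. We may enlarge $\Sigma_c$ so that it is invariant under conjugation by $A_I$, the stabilizer of $c$. Then the sets $\Sigma_{ac}=a\Sigma_ca^{-1}$ are well defined, and by Lemma \ref{lem:blocks}(i) they satisfy the hypotheses of Proposition \ref{prop:wreath}. So $G_I$ has $\Sm_n$. By Lemma \ref{lem:helly}, so does $E_b$.
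\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chevalley}]
We have $r\geq2^{n+2}N$. For each nonempty $J\subset\{0,\dots,n+1\}$, choose an integer $m_J\in\{1,\dots,N\}$ with
\[ m_J\equiv(-1)^{|J|+1}\,r\pmod N . \]
For every nonempty $L\subset\{0,\dots,n+1\}$ we then have
\begin{equation}\label{eq:congruence}
\sum_{\emptyset\neq J\subset L}m_J\equiv r\pmod N .
\end{equation}
The sum of all the $m_J$ is less than $r$. After adding a multiple of $N$ to one of them, we may assume that it equals $r$.

Partition $\{1,\dots,r\}$ into sets $c_J$ with $|c_J|=m_J$, and put $b_i=\bigcup_{J\ni i}c_J$. The sets $b_0,\dots,b_{n+1}$ have a common point and cover $\{1,\dots,r\}$. For nonempty $I$, Lemma \ref{lem:blocks}(ii) shows that the groups $E_{b_i}$ with $i\in I$ generate $E_{b_I}$, where $b_I=\bigcup_{i\in I}b_i$.

Suppose $I$ is proper, and let $L$ be its complement. The complement of $b_I$ is the union of the $c_J$ with $J\subset L$. By \eqref{eq:congruence}, $|b_I|$ is a multiple of $N$, so $E_{b_I}$ has $\Sm_n$ by Lemma \ref{lem:multiple}. Lemma \ref{lem:helly} now shows that $E_r(\cO)$ has $\Sm_n$.
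\end{proof}

\section{Finite orbits}

We use the notation of Section \ref{sec:symm}.

\subsection{Subgroups of infinite index}
Where \cite{CMW1,CMW2,FL} use a volume contracting flow, we use a Poincar\'e series as a Morse function.

\begin{prop}\label{prop:gap}
Let $r\geq4$ be even, and let $S$ be a subgroup of infinite index in a torsion-free cocompact lattice $\Gamma\subset\Spin(r,r)$. Then $S\backslash\cX$ is homotopy equivalent to a CW complex of dimension less than $r^2-(r-1)/12$.
\end{prop}

\begin{proof}
Put $\theta=2-\frac1{2r}$ and $\phi=\Xi^\theta$. Then
\[ \Hess\phi=\theta\,\Xi^{\theta-1}\Hess\Xi+\theta(\theta-1)\,\Xi^{\theta-2}\,d\Xi\otimes d\Xi . \]
Since $\theta>1$, the estimates \eqref{eq:xi} give
\begin{equation}\label{eq:phi}
\Hess\phi\geq-\theta(2r-3)\,\phi\,\mathbf g,\qquad\Delta\phi\leq-\theta(2-\theta)|\rho|^2\,\phi .
\end{equation}
For $x=go$ and $y=ho$, write $\phi(x,y)=\phi(g^{-1}h)$. This kernel is symmetric and $G$--invariant, and its logarithm is Lipschitz in each variable. Define
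\[ u(x)=\sum_{s\in S}\phi(o,sx). \]
We claim that the series converges, and that $u$ tends to $0$ at infinity in $S\backslash\cX$.

Let $\pi$ be the representation of $G$ on $L^2(S\backslash G)$. It has no nonzero invariant vectors, since $S$ has infinite covolume. Choose $\varepsilon>0$ smaller than the injectivity radius of $\Gamma\backslash\cX$. Let $B_x\subset\cX$ be the ball of radius $\varepsilon$ about $x$, and let $v_x$ be the characteristic function of its image in $S\backslash\cX$. We regard $v_x$ as a $K$--invariant vector of $\pi$. Its norm does not depend on $x$. With Haar measure suitably normalized, there is a constant $C_1$ such that
\begin{equation}\label{eq:unfold}
u(x)\leq C_1\int_{B_o}\int_{SB_x}\phi(y,z)\,dz\,dy=C_1\int_G\phi(g)\,\langle\pi(g)v_x,v_o\rangle\,dg .
\end{equation}
Write the last integral in the coordinates $K\exp(\fa^+)K$. By Theorem \ref{thm:oh}, the integrand, including the density of Haar measure, is bounded independently of $x$ by a polynomial in $|a|$ times
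\[ e^{(2-\theta)\rho(a)-\eta(a)} . \]
On $\fa^+$ we have $|a_{2i}|\leq a_{2i-1}$, so $\rho(a)\leq2(r-1)\eta(a)$. The exponent is therefore at most $-\eta(a)/r\leq-|a|/r^{3/2}$, and the bound is integrable. Thus $u(x)$ is finite. For fixed $g$, the coefficient $\langle\pi(g)v_x,v_o\rangle$ vanishes once $x$ is far enough from the orbit $So$. So $u$ tends to $0$ at infinity, by \eqref{eq:unfold} and dominated convergence. This proves the claim.

Every covariant derivative of $\phi$ is bounded by a constant times $\phi$. So $u$ is a smooth positive function on $S\backslash\cX$, and the series may be differentiated term by term. The inequalities \eqref{eq:phi} are linear in $\phi$, so they hold for $u$. Suppose that $\Hess u$ has exactly $\kappa$ negative eigenvalues at some point. Then
\[ -\kappa\,\theta(2r-3)\,u\leq\Delta u\leq-\theta(2-\theta)|\rho|^2\,u \]
at that point. By \eqref{eq:rho},
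\[ \kappa\geq\frac{(2-\theta)|\rho|^2}{2r-3}=\frac{(r-1)(2r-1)}{12(2r-3)}>\frac{r-1}{12}. \]

Having more than $(r-1)/12$ negative eigenvalues at every point is an open condition in the strong $C^2$ topology. So there is a Morse function $u'$ with this property and with $|u'-u|<u/2$. Then $1/u'$ is a proper positive Morse function on $S\backslash\cX$. Its index at a critical point is the number of positive eigenvalues of $\Hess u'$, which is less than $r^2-(r-1)/12$. The proposition follows from \cite[Theorem 3.5]{Milnor}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:finite}}
Let $\Gamma$ act on an acyclic complex $X$ of dimension at most $n$. Let $X_f$ be the union of the finite orbits. It is a subcomplex, and it does not change when we pass to a subgroup of finite index. By Selberg's lemma we may assume that $\Gamma$ is torsion-free.

Suppose that $X_f$ is not acyclic. Let $k$ be the largest integer with $H=H_k(X,X_f)\neq0$, so that $0\leq k\leq n$. We have $H\cong\widetilde H_{k-1}(X_f)$, and every chain of $X_f$ has a finite orbit. After replacing $\Gamma$ by a subgroup of finite index, we may therefore assume that
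\begin{equation}\label{eq:invariants}
H^\Gamma\neq0 .
\end{equation}

Put $C_i=C_i(X,X_f)$. Each $C_i$ is a direct sum of modules $\FF[\Gamma/S]$, with $S$ of infinite index. The manifold $\Gamma\backslash\cX$ is closed, orientable and aspherical, of dimension $r^2$. By Poincar\'e duality and Shapiro's lemma, $H^j(\Gamma;C_i)$ is a direct sum of groups $H_{r^2-j}(S)$. Since $(r-1)/12\geq n$, Proposition \ref{prop:gap} gives
\begin{equation}\label{eq:vanish}
H^j(\Gamma;C_i)=0\qquad\text{for all $i$ and all $j\leq n$.}
\end{equation}

Let $B_i\subset Z_i\subset C_i$ be the boundaries and the cycles. For $i>k$ we have $B_i=Z_i$, and hence an exact sequence $0\to B_i\to C_i\to B_{i-1}\to0$. By \eqref{eq:vanish}, the connecting maps are injections
\[ H^1(\Gamma;B_k)\hookrightarrow H^2(\Gamma;B_{k+1})\hookrightarrow\dots\hookrightarrow H^{n-k+1}(\Gamma;B_n). \]
The last group is zero, because $B_n=0$. So $H^1(\Gamma;B_k)=0$, and the map $Z_k^\Gamma\to H^\Gamma$ is surjective. But $Z_k^\Gamma\subset C_k^\Gamma=0$. This contradicts \eqref{eq:invariants}.\qed

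\section{Congruence subgroups}

\subsection{Prime power level}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Gamma=\Gamma_r(\ell)$ act on an acyclic complex $X$ of dimension at most $n$. Since $r\geq10^{n+2}>12n$, Theorem \ref{thm:finite} shows that the union $X_f$ of the finite orbits is acyclic.

The complex $X_f$ is the union of the subcomplexes $X^N$, where $N$ ranges over the normal subgroups of finite index in $\Gamma$. So the action on $X_f$ extends to an action of the profinite completion $\widehat\Gamma$, with open cell stabilizers. Put $\cO=\ZZ[\sqrt2]$. By Theorem \ref{thm:csp}, we have $\widehat\Gamma\cong P\times T$, where
\[ P=\prod_{v\mid p}\ker\bigl(\cG(\cO_v)\to\cG(\cO_v/\ell\cO_v)\bigr),\qquad T=\prod_{v\nmid p}\Spin_{2r}(\cO_v). \]
The group $P$ is pro-$p$. By Lemma \ref{lem:prop}, the complex $Y=X_f^P$ is acyclic. The group $T$ acts on $Y$, and $X^\Gamma=Y^T$.

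The group $T$ is the inverse limit of the groups $\Spin_{2r}(\cO/m\cO)$, over the positive integers $m$ prime to $p$. A simply connected Chevalley group over a finite commutative ring is generated by its root elements, since such a ring is a product of local rings (see \cite{Abe}). So the natural homomorphism $E_r(\cO)\to T$ has dense image. As cell stabilizers are open, $Y^T$ is the fixed set of $E_r(\cO)$ in $Y$. It is acyclic by Theorem \ref{thm:chevalley}.
\end{proof}

Corollary \ref{cor:manifold} follows: take $\ell=3$ and a multiple $r$ of $4$ with $r\geq r(n,3)$, and consider the manifold $\Gamma_r(3)\backslash\cX$.

\subsection{Other levels}\label{sec:other}
Let $p$ and $p'$ be distinct primes. The group $\ZZ/p\times\ZZ/p'$ acts on $S^3=S^1*S^1$ by rotating the two circles, and it fixes no point. Conner and Floyd \cite{CF} construct an equivariant map $S^3\to S^3$ of degree zero. The mapping telescope of its iterates is a contractible $4$--complex without a global fixed point. So no group that surjects onto $\ZZ/p\times\ZZ/p'$ has $\FC_4$. Every lattice in (3) and (4) of the Introduction has a finite index subgroup that does so. Indeed, such a lattice is either virtually free, or virtually a surface group, or $S$--arithmetic, and in the last case one takes a congruence subgroup as in the next proof.

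\begin{proof}[Proof of Corollary \ref{cor:level}]
If $\ell$ is a prime power, apply Theorem \ref{thm:main}. Suppose instead that $\ell$ is divisible by distinct primes $p$ and $p'$. By Theorem \ref{thm:csp}, the profinite completion of $\Gamma_r(\ell)$ surjects onto the product of a nontrivial pro-$p$ group and a nontrivial pro-$p'$ group. So $\Gamma_r(\ell)$ surjects onto $\ZZ/p\times\ZZ/p'$, and it does not have $\FC_4$.
\end{proof}

\begin{remark}
The coefficients in Theorem \ref{thm:main} must match the level. If $\ell>1$ is a power of $p$, then $\Gamma_r(\ell)$ surjects onto $\ZZ/p$, and so rotates a circle without fixed points. Given a prime $p'\neq p$, choose a power $d>1$ of $p'$ with $d\equiv1\pmod p$. The map $z\mapsto z^d$ is equivariant, and its mapping telescope is a mod $p'$ acyclic $2$--complex without a fixed point.
\end{remark}

\begin{remark}
The bound $r(n,p)$ grows faster than exponentially in $n$, while Theorem \ref{thm:finite} needs only $r>12n$. We do not know whether Theorem \ref{thm:main} holds with $r$ linear in $n$ for fixed $p$. Our groups contain $\ZZ^2$, and we do not know whether torsion-free hyperbolic groups with $\FC_n$ exist for every $n$.
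\end{remark}

\end{document}
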